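\documentclass[12pt,reqno]{article}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def \proof {\noindent {\bf Proof.}\ \ }
\def \endproof {{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}

\def \R {\mathbb{R}}
\def \E {\mathbb{E}}
\def \P {\mathbb{P}}
\def \F {\mathbb{F}}
\def \AA {\mathcal{A}}
\def \EE {\mathcal{E}}
\def \FF {\mathcal{F}}
\def \GG {\mathcal{G}}
\def \MM {\mathcal{M}}
\def \PP {\mathcal{P}}
\def \e {\varepsilon}
\def \s {\sigma}
\def \w {\omega}
\def \conv {{\rm conv}}
\def \VC {{\rm VC}}
\def \fat {{\rm fat}}

\begin{document}
\title{Entropy, dimension and the failure of the Sauer--Shelah bound
for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

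\begin{abstract}
Rudelson and Vershynin bounded the $\ell_\infty$-entropy of a convex
body in $[-1,1]^n$ by $v \log^{1+\e}(n/v)$, where $v$ is its VC
dimension at a scale proportional to $\e$, and conjectured that
$v\log(n/v)$ suffices. We show that at every fixed scale the exponent
of the logarithm must exceed $1$. This also disproves their Covering
Conjecture, and shows that the $\ell_p$-entropy can grow faster than
$p$ times the VC dimension.
\end{abstract}

\section{Introduction}

If no coordinate projection of a set $A \subset \{0,1\}^n$ onto more
than $v$ coordinates is a full cube, then $\log|A| \le v\log(en/v)$.
This is the Sauer--Shelah lemma, and our subject is whether convex
bodies obey a bound of the same form. Let $B_p^n$ be the unit ball of
$\ell_p^n$ and let $K \subset B_\infty^n$ be a convex body. Write
$\VC(K,t)$ for the largest cardinality of a set
$\s \subset \{1,\ldots,n\}$ whose coordinate projection $P_\s K$
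contains a translate of $[0,t]^\s$. Write $N(K,D,t)$ for the least
number of translates of $tD$ that cover $K$. The question is whether
there are absolute constants $C,c>0$ such that, for $0<t<1$,
\begin{equation}                                    \label{conj}
  \log N(K,B_\infty^n,t) \le C v \log(2n/vt),
  \qquad v = \VC(K,ct).
\end{equation}

Estimates in this direction start with Alon, Ben-David, Cesa-Bianchi
and Haussler \cite{ABCH}, who obtained a squared logarithm and asked
whether the square is needed. The main theorem of Mendelson and
Vershynin \cite{MV1} gives, with $v$ as above and $1<p<\infty$,
\begin{equation}                                    \label{mv}
\begin{split}
  \log N(K,n^{1/p}B_p^n,t) &\le C p^2 \log^2(2/t) \cdot v, \\
  \log N(K,B_\infty^n,t) &\le C v \log^2(2n/vt).
\end{split}
\end{equation}
For fixed $p$, the same authors later reduced $\log^2(2/t)$ to the
optimal $\log(2/t)$ \cite{MV2}. For the cube, Rudelson and Vershynin
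\cite{RV} proved that for every $0<\e<1$,
\begin{equation}                                    \label{rv}
  \log N(K,B_\infty^n,t) \le C v \log(2n/vt)\cdot \log^\e(2n/v),
  \qquad v = \VC(K,c\e t).
\end{equation}
They conjectured that the factor $\log^\e(2n/v)$ can be removed, that
is, that \eqref{conj} holds.

Recently Aiyer, Mansour, Moran, Shao and Waknine \cite{AMMSW} settled
the case in which $v$ stays fixed and $n \to \infty$. They showed that
the entropy is $O(\log n)$ once the covering radius exceeds twice the
scale at which the dimension is measured, with a constant depending on
the dimension. They also gave a lower bound $\log^{2-o(1)} n$, but only
for radii below that scale. Neither statement decides \eqref{conj}; see
\cite[Table 1]{AHMW} for a recent comparison of the known bounds. Our
main result is that \eqref{conj} fails by a power, however small $c$ is.

\begin{theorem}                                     \label{main}
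  For every $0<\e<1$ there are $\gamma \ge \exp(-\exp(C/\e))$ and
  $L \ge 1$, depending only on $\e$, with the following property. For
  all integers $v \ge L$ and $n \ge Lv$ there is a symmetric convex
  body $K \subset B_\infty^n$ such that $\VC(K,\e) \le v$ and, for
  every $0<t<1$,
  \begin{equation}                                  \label{lower}
    \log N(K,B_\infty^n,t) \ge
    v \log(n/v) \cdot \min\{v, \log(n/v)\}^{\gamma}.
  \end{equation}
\end{theorem}

Thus \eqref{rv} has the correct form. Let $\gamma^*(\e)$ be the infimum
of the numbers $\gamma$ such that
$\log N(K,B_\infty^n,1/2) \le C(\e,\gamma)\, v\log^{1+\gamma}(2n/v)$
whenever $\VC(K,\e) \le v \le n$. Then for small $\e$,
$$
  \exp(-\exp(C/\e)) \le \gamma^*(\e) \le C\e .
$$
The exponent of the logarithm therefore tends to $1$ with the scale but
never equals $1$. We do not determine the order of $\gamma^*(\e)$
between these bounds. The excess factor in \eqref{lower} has to stay
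bounded when $v$ does, by \cite{AMMSW}. On the other hand, letting
$n\to\infty$ in \eqref{lower} shows that the coefficient of $\log n$ in
their estimate can be as large as $v^{1+\gamma}$.

The method of \cite{RV} is built around the {\em cell content}
$\Sigma(K)$. This is the total number of unit cubes with integer
vertices contained in the coordinate projections of $K$, where the
projection of rank zero contributes $1$. The Covering Conjecture
\cite[Section 2]{RV} asserts that every convex body satisfies
\begin{equation}                                    \label{covering}
  N(K,[0,1]^n,1) \le \Sigma(CK)^C .
\end{equation}

\begin{corollary}                                   \label{both}
  Whatever the constants $C,c>0$, each of \eqref{conj} and
  \eqref{covering} fails for some symmetric convex body in every
  sufficiently large dimension.
\end{corollary}

The same phenomenon governs the factor $p^2$ in \eqref{mv}. It can be
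lowered to $p^{1+\e}$, but not to $p$.

\begin{theorem}                                     \label{bp}
  Let $0<\e<1$.
  \begin{enumerate}
  \item[(i)] For every convex body $K\subset B_\infty^n$,
  $1\le p<\infty$ and $0<t<1$,
  $$
    \log N(K,n^{1/p}B_p^n,t) \le
    C p^{1+\e}\log(2/t)\cdot \VC(K,c\e t).
  $$
  \item[(ii)] Let $\gamma$ be as in Theorem \ref{main}. For every
  sufficiently large $p$ there are $n$ and a symmetric convex body
  $K\subset B_\infty^n$, with $\VC(K,\e)\ge1$, such that
  $$
    \log N(K,n^{1/p}B_p^n,1/3) \ge p^{1+\gamma/2}\cdot \VC(K,\e).
  $$
  \end{enumerate}
\end{theorem}

Part (i) is a short deduction from a covering theorem of \cite{RV}; the
new content is part (ii).

The closest precedent for our construction is the recent counterexample
of OpenAI \cite{O} to the duality conjecture for metric entropy. Three
ideas are taken from there. The separated points are symmetric
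$h$-linear forms on $\F_q^r$. Each coordinate depends only on the
contraction of the form with one direction, which carries a fraction of
about $h/r$ of its information. Finally, distances are recorded on a
logarithmic scale, so that the triangle inequality costs little. These
ideas give a set $A\subset\R^n$ with $\log|A|$ of order $r\log n$. To
contradict \eqref{conj} one must also keep the dimension of $A$ far
below $r$, and this is the task of the present paper.

We do it by arranging the directions in a tournament. A coordinate
attached to the direction $\w$ may disregard only directions that $\w$
beats. Every small set of directions is beaten by some $\w$, and this
keeps the points separated. In any large set of directions, however,
most are beaten by many others. Hence agreement on many coordinates
forces a weak agreement on further ones, and this prevents shattering.
We measure the strength of an agreement by the probability that a
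sparse random set of directions detects it.

Section \ref{s:zeros} contains the algebraic input, a bound on the zero
patterns of functionals on polynomials. In Section \ref{s:discrete} we
construct a large separated subset of a discrete product space with
small dimension. Section \ref{s:convex} passes to convex bodies and
proves Theorem \ref{main} and Corollary \ref{both}. Theorem \ref{bp} is
proved in Section \ref{s:bp}.

The letters $C$ and $c$ stand for positive absolute constants, not
necessarily the same at each occurrence. Logarithms are natural unless
a base is shown, and $[m]=\{1,\ldots,m\}$.

\section{Zero patterns of functionals on polynomials} \label{s:zeros}

Fix an integer $h\ge3$, let $r$ be sufficiently large in terms of $h$,
and put $\kappa=r\log^2r$. Let $\PP_j$ be the space of homogeneous
polynomials of degree $j$ in the variables $\xi_1,\ldots,\xi_r$ over
the finite field $\F_q$. Its dimension $d_j=\binom{r+j-1}{j}$ satisfies
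\begin{equation}                                    \label{dims}
  d_j\le r^j, \qquad d_h/d_{h-1}\ge r/h .
\end{equation}
Let $X$ be the dual space of $\PP_h$. Given a finite set $T$ and linear
forms $u_\tau\in\PP_1$, $\tau\in T$, we write
$u_S=\prod_{\tau\in S}u_\tau$ for $S\subset T$.

\begin{definition}
  A set $S\subset T$ with $|S|\le h$ {\em kills} $z\in X$ if $z$
  vanishes on $u_S\PP_{h-|S|}$. The subspace of all $z$ killed by $S$
  is denoted by $X_S$, and $\MM(z)$ is the family of inclusion-minimal
  sets that kill $z$.
\end{definition}

Clearly $X_\emptyset=\{0\}$, the codimension of $X_{\{\tau\}}$ is at
most $d_{h-1}$, and
\begin{equation}                                    \label{monotone}
  X_S+X_{S'}\subset X_{S\cup S'} \qquad \text{whenever } |S\cup S'|\le h .
\end{equation}
The result of this section says that for generic forms $\MM(z)$ is
small, however large $T$ may be.

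\begin{theorem}                                     \label{zeros}
  If $q>h^2r^h|T|^{hr^h}$, then the forms $u_\tau$ can be chosen so
  that for every $z\ne0$ and $1\le i\le h$, the family $\MM(z)$ has at
  most $\kappa^i$ members of cardinality $i$.
\end{theorem}

Call a nonempty family $\GG$ of $j$-element sets {\em spread} if every
set $S$ lies in at most $\kappa^{-|S|}|\GG|$ of its members. This
notion, and the passage to a spread link used below, are familiar from
the work on sunflowers \cite{ALWZ}.

\begin{lemma}                                       \label{spread}
  Let $1\le j\le h$ and let $\GG$ be a spread family of $j$-element
  subsets of $T$. Then for some choice of the forms $u_\tau$, the
  polynomials $u_G$, $G\in\GG$, span $\PP_j$.
\end{lemma}

\proof A fixed $j$-element set meets every part of a random partition
$T=T_1\cup\cdots\cup T_j$ with probability $j!/j^j\ge3^{-h}$. Fix a
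partition for which the family $\GG'$ of such members of $\GG$ has
$|\GG'|\ge3^{-h}|\GG|$. Choose each $u_\tau$ independently and
uniformly among $\xi_1,\ldots,\xi_r$.

Fix a monomial $\xi_{i_1}\cdots\xi_{i_j}$. The random set
$\Gamma=\bigcup_l\{\tau\in T_l: u_\tau=\xi_{i_l}\}$ contains each
element independently with probability $1/r$. If $G\in\GG'$ lies in
$\Gamma$, then $u_G$ is the given monomial. Let $Z$ be the number of
such $G$, so that $\mu=\E Z=|\GG'|r^{-j}$. Janson's inequality
\cite[Theorem 2.14]{JLR} states that
$\P\{Z=0\}\le\exp(-\mu^2/2\Delta)$, where $\Delta$ is the sum of
$\P\{G\cup G'\subset\Gamma\}$ over all ordered pairs of intersecting
members of $\GG'$, equal pairs included. Grouping the pairs by
$S=G\cap G'$ gives
$$
  \Delta\le\sum_{G\in\GG'}\ \sum_{\emptyset\ne S\subset G}
     3^h\kappa^{-|S|}|\GG'|\, r^{|S|-2j}
  \le 6^h\,\frac{r}{\kappa}\,\mu^2 .
$$
Hence $\P\{Z=0\}\le\exp(-\frac12 6^{-h}\log^2r)<r^{-h}$. There are at
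most $r^h$ monomials, so with positive probability all of them occur.
\endproof

\noindent{\bf Proof of Theorem \ref{zeros}.}
For $j\le h$ and any $d_j$ subsets $G$ of $T$ of cardinality $j$,
consider the determinant of the corresponding polynomials $u_G$ in the
monomial basis of $\PP_j$. It is a polynomial of degree at most $hr^h$
in the coefficients of the forms $u_\tau$, and there are at most
$h|T|^{hr^h}$ such determinants. The product of those that are not the
zero polynomial has degree less than $q$, so it is nonzero at some
point over $\F_q$. Fix the forms given by this point. By Lemma
\ref{spread}, the polynomials $u_G$, $G\in\GG$, now span $\PP_j$ for
{\em every} spread family $\GG$ of $j$-element sets, $1\le j\le h$.

Suppose that the family $\FF$ of $i$-element members of $\MM(z)$ has
$|\FF|>\kappa^i$. Let $S_0$ be inclusion-maximal among the sets $S$
that lie in at least $\kappa^{-|S|}|\FF|$ members of $\FF$; the empty
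set is one of these. An $i$-element set lies in at most one member, so
$j=i-|S_0|\ge1$. By maximality, the family
$\GG=\{G\setminus S_0: S_0\subset G\in\FF\}$ is spread. Therefore
$u_{S_0}\PP_{h-|S_0|}$ is spanned by the subspaces
$u_{S_0}u_G\PP_{h-i}$, $G\in\GG$, and $z$ vanishes on each of them. So
$S_0$ kills $z$, although it is a proper subset of a minimal killing
set. This is a contradiction.
\endproof

\section{$B_\infty^n$-entropy in a discrete product space}
\label{s:discrete}

For sets that are not convex we use the fat-shattering dimension. A set
$\s\subset[n]$ is {\em $t$-shattered} by $A\subset\R^n$ if there are
levels $(\lambda_i)_{i\in\s}$ such that for each $I\subset\s$ some
$x\in A$ has $x(i)\le\lambda_i$ on $I$ and $x(i)\ge\lambda_i+t$ on
$\s\setminus I$. The largest cardinality of such a set is $\fat(A,t)$.

\begin{theorem}                                     \label{discrete}
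  Let $k\ge3$ be an integer and $h=2^k+1$. There are
  $\delta\ge\frac18 6^{-2^k}$ and $r_0$, depending only on $k$, such
  that the following holds. For every integer $r\ge r_0$ and every
  prime power $q$ with $\log q\ge r^{3h}$, there are
  $n\le q^{2d_{h-1}}$ and a set $A\subset\{0,1,\ldots,k+1\}^n$ of
  cardinality $q^{d_h}$ such that $\|x-x'\|_\infty=k+1$ for all
  distinct $x,x'\in A$, and
  $$
    \fat(A,4)\le 2k\,r^{1-\delta}.
  $$
\end{theorem}

By \eqref{dims}, $\log|A|\ge(r/2h)\log n$, while the dimension of $A$
is of smaller order than $r$. In the rest of this section $k$ is fixed
and $r$ is sufficiently large in terms of $k$.

Put $R=r^{h+1}$. Let $T$ be a tournament on $4^R$ vertices in which,
for every set of at most $R$ vertices, some other vertex beats all its
members. As observed by Erd\H{o}s \cite{Er}, a random tournament will
do: it fails with probability at most
$|T|^R(1-2^{-R})^{|T|-R}<1$. Since $\log q\ge r^{3h}$, Theorem
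\ref{zeros} applies, and we fix the forms $u_\tau$ it provides. Set
$\eta=1/(4\kappa)$. For $z\ne0$, the family $\MM=\MM(z)$ and its union
$V(\MM)$ satisfy
\begin{equation}                                    \label{small}
  |\MM|\le R, \qquad |V(\MM)|\le R, \qquad
  \sum_{G\in\MM}(2\eta)^{|G|}\le1 .
\end{equation}

\begin{definition}
  A {\em test} is a pair $a=(\w,\MM)$, where $\MM=\MM(z)$ for some
  $z\ne0$ and the vertex $\w$ beats every vertex of $V(\MM)$. For
  $W\subset T$ we put
  $$
    \Psi_a(W)=\sum_{G\in\MM,\ G\cap W\ne\emptyset}\eta^{|G\setminus W|}.
  $$
\end{definition}

There are at most $(|T|+1)^{hR+1}\le q$ tests. The function $\Psi_a$
measures how close $W$ comes to containing a member of $\MM$. It is
increasing in $W$, depends only on $W\cap V(\MM)$, and is at least $1$
if $W$ contains a member of $\MM$.

For $0<\theta\le1$, let $W_\theta$ be the random subset of $T$ that
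contains each vertex independently with probability
$1-e^{-\theta\eta}\le\theta\eta$. The union of independent sets
$W_{\theta_1}$ and $W_{\theta_2}$ is distributed as
$W_{\theta_1+\theta_2}$. By \eqref{small},
\begin{equation}                                    \label{mean}
  \E\,\Psi_a(W_\theta)\le\sum_{G\in\MM}\ \sum_{\emptyset\ne S\subset G}
     (\theta\eta)^{|S|}\eta^{|G|-|S|}\le\theta .
\end{equation}
Moreover, for every fixed $W\subset T$,
\begin{equation}                                    \label{increment}
  \E\,\big[\Psi_a(W\cup W_\theta)-\Psi_a(W_\theta)\big]\le2^h\Psi_a(W).
\end{equation}
Indeed, only the sets $G$ that meet $W$ contribute to the difference,
and each contributes at most
$\E\,\eta^{|G\setminus(W\cup W_\theta)|}\le(2\eta)^{|G\setminus W|}$.

Next we fix the parameters. Let
$$
  b_0=1,\quad b_{s+1}=(b_s+2)^2,\quad Q=\prod_{s=0}^{k-1}(b_s+2),\quad
  \delta=\frac1{8Q},\quad \theta_*=r^{-2\delta}.
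$$
By induction $2(b_s+2)\le6^{2^s}$, so $Q\le6^{2^k}$. Define finite sets
of densities by downward recursion:
$$
  \Theta_k=\{\theta_*\},\qquad
  \Theta_s=\bigcup_{\theta\in\Theta_{s+1}}
     \{\theta,\ \theta^{b_s+2},\ \theta-\theta^{b_s+2}\}.
$$
Each $\Theta_s$ has at most $3^k$ elements. They lie in $(0,\theta_*]$,
and hence are as small as we wish in terms of $k$. Since
$\min\Theta_s\ge(\min\Theta_{s+1})^{b_s+2}$, we have
\begin{equation}                                    \label{rho}
  \theta^{b_s}\ge\theta_*^Q=r^{-1/4}
  \qquad\text{for } 0\le s<k,\ \theta\in\Theta_{s+1}.
\end{equation}

\begin{definition}
  For $0\le s\le k$, $z\in X$ and $W\subset T$, let $D_s(z,W)$ be the
  set of vertices $\tau$ such that $S\cup\{\tau\}$ kills $z$ for some
  $S\subset W$ with $|S|\le2^s$. For a test $a=(\w,\MM)$ put
  \begin{align*}
    \EE_{s,\theta}(a,z)&=\big\{W\subset T:\ \w\in D_s(z,W),\
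        \Psi_a(W)\le2^{s+1}\theta\big\},\\
    U_s(a)&=\big\{z\in X:\
        \P\{W_\theta\in\EE_{s,\theta}(a,z)\}\ge\theta^{b_s}
        \ \text{ for all }\theta\in\Theta_s\big\}.
  \end{align*}
\end{definition}

The sets $U_s(a)$ behave like balls of radius $2^s$ about the origin,
and together they separate points.

\begin{lemma}                                       \label{balls}
  Let $a=(\w,\MM)$ be a test.
  \begin{enumerate}
  \item[(i)] Each $U_s(a)$ is symmetric, contains $0$, and is invariant
  under translations by $X_{\{\w\}}$.
  \item[(ii)] $U_s(a)+U_s(a)\subset U_{s+1}(a)$ for $s<k$. In
  particular, $U_s(a)\subset U_{s+1}(a)$.
  \item[(iii)] For every $z\ne0$ there is a test $a'$ with
  $z\notin U_k(a')$.
  \end{enumerate}
\end{lemma}

\proof (i) Symmetry and invariance hold because $X_{S\cup\{\w\}}$ is a
subspace containing $X_{\{\w\}}$. For $z=0$ we always have
$\w\in D_s(z,W)$, and by \eqref{mean} and Markov's inequality
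$\Psi_a(W_\theta)\le2^{s+1}\theta$ with probability at least
$1/2\ge\theta^{b_s}$.

(ii) Let $z,z'\in U_s(a)$ and $\theta\in\Theta_{s+1}$. Write $b=b_s$,
$\theta_1=\theta^{b+2}$ and $\theta_2=\theta-\theta_1\ge\theta/2$, so
that $\theta_1,\theta_2\in\Theta_s$. Let $W$ and $W'$ be independent
copies of $W_{\theta_1}$ and $W_{\theta_2}$. With probability at least
$\theta_1^b$ we have $W\in\EE_{s,\theta_1}(a,z)$; condition on such a
$W$. By \eqref{increment} and Markov's inequality,
$$
  \P\{\Psi_a(W\cup W')-\Psi_a(W')>\theta\}
  \le 2^{h+s+1}\theta^{b+1}\le\tfrac12(\theta/2)^b .
$$
On the other hand, $W'\in\EE_{s,\theta_2}(a,z')$ with probability at
least $(\theta/2)^b$. Thus, with probability at least
$\frac12(\theta/2)^b$, this inclusion holds and also
$\Psi_a(W\cup W')\le2^{s+1}\theta_2+\theta\le2^{s+2}\theta$. In that
case $\w\in D_{s+1}(z+z',W\cup W')$ by \eqref{monotone}. We conclude
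that $W\cup W'\in\EE_{s+1,\theta}(a,z+z')$ with probability at least
$$
  \theta^{b(b+2)}\cdot\tfrac12(\theta/2)^b
  \ge\theta^{b^2+3b+1}\ge\theta^{b_{s+1}} .
$$

(iii) By \eqref{small} and the choice of $T$, there is a test of the
form $a'=(\w',\MM(z))$. If $S\subset W$ and $S\cup\{\w'\}$ kills $z$,
then $S\cup\{\w'\}$ contains a member of $\MM(z)$. Since
$\w'\notin V(\MM(z))$, this member lies in $W$, and so
$\Psi_{a'}(W)\ge1>2^{k+1}\theta_*$. Hence $\EE_{k,\theta_*}(a',z)$ is
empty.
\endproof

The orientation of $T$ is used again in the next lemma. It shows that a
test is affected by all the vertices that beat its own.

\begin{lemma}                                       \label{influence}
  Let $a=(\w,\MM)$ be a test, $z\in X$, $s<k$, $\theta\in\Theta_{s+1}$
  and $1\le\beta\le r$. Let $\AA$ consist of the sets $W$ such that
  $\Psi_a(W)\le2^{s+1}\theta$, and $\w$ either belongs to $D_s(z,W)$ or
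  is beaten by at least $\beta$ vertices of $D_s(z,W)$. Then
  $$
    \P\{W_\theta\in\AA\}\le
    \frac{2h}{\theta\eta\beta}\ \P\{W_\theta\in\EE_{s+1,\theta}(a,z)\}.
  $$
\end{lemma}

\proof Write $\EE=\EE_{s+1,\theta}(a,z)$ and let $W\in\AA\setminus\EE$.
Then $\w\notin D_s(z,W)$, so at least $\beta$ vertices
$\tau\in D_s(z,W)$ beat $\w$. Consider one of them. It lies outside
$V(\MM)$, because $\w$ beats all of $V(\MM)$, and therefore
$\Psi_a(W\cup\{\tau\})=\Psi_a(W)$. Choose $S\subset W$, $|S|\le2^s$,
such that $S\cup\{\tau\}$ kills $z$. Then $|S\cup\{\tau\}|\le2^{s+1}$
and $S\cup\{\tau,\w\}$ kills $z$. Thus $W\cup\{\tau\}\in\EE$. In
particular $\tau\notin W$, and
$$
  \P\{W_\theta=W\cup\{\tau\}\}=(e^{\theta\eta}-1)\,\P\{W_\theta=W\}
  \ge\theta\eta\,\P\{W_\theta=W\}.
$$

A given $W'\in\EE$ arises in this way from at most $h$ pairs
$(W,\tau)$. To see this, fix $S'\subset W'$ with $|S'|\le2^{s+1}\le h$
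such that $S'\cup\{\w\}$ kills $z$. Removing from $W'$ a vertex outside
$S'$ leaves a member of $\EE$, so $\tau$ must belong to $S'$. Summing
over all pairs, we obtain
$$
  \theta\eta\beta\ \P\{W_\theta\in\AA\setminus\EE\}
  \le h\,\P\{W_\theta\in\EE\}.
$$
Since $\theta\eta\beta\le1$, the lemma follows.
\endproof

We also need the following standard fact.

\begin{lemma}                                       \label{dominate}
  Let $D$ be a set of at most $m$ vertices of a tournament, and let
  $\beta\ge1$ be an integer. There is $D^*\subset D$ with
  $|D^*|\le\beta(\log_2m+1)$ such that every vertex of
  $D\setminus D^*$ is beaten by at least $\beta$ vertices of $D^*$.
\end{lemma}

\proof For $\beta=1$, select a vertex that beats at least half of the
others, discard it and those it beats, and continue. In general, apply
this case $\beta$ times, each time to the vertices not yet selected.
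\endproof

We can now show that consecutive balls cannot shatter many tests. The
plan is to encode each pattern by a short list. This is a randomized
form of the disambiguation of partial classes studied in \cite{AHHM}.

\begin{proposition}                                 \label{noshatter}
  Let $m=\lceil r^{1-\delta}\rceil$ and $s<k$, and let
  $a_1,\ldots,a_m$ be tests, not necessarily distinct. It is impossible
  that for every $I\subset[m]$ there is $z_I\in X$ with
  $$
    z_I\in U_s(a_l)\ \text{ for } l\in I, \qquad
    z_I\notin U_{s+1}(a_l)\ \text{ for } l\notin I .
  $$
\end{proposition}

\proof Assume that such points exist, and let $\w_l$ be the vertex of
$a_l$. For $\theta\in\Theta_{s+1}\subset\Theta_s$ put
$$
  \rho_\theta=\theta^{b_s},\qquad
  \nu_\theta=\Big\lceil\frac{\log^2r}{\rho_\theta}\Big\rceil,\qquad
  \beta_\theta=\Big\lfloor\frac{\rho_\theta m}{\log^5r}\Big\rfloor .
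$$
By \eqref{rho}, $1\le\beta_\theta\le r$. Recalling that
$\eta=1/(4r\log^2r)$ and $\theta\le r^{-2\delta}$, we get
\begin{equation}                                    \label{beta}
  \eta\beta_\theta\ge\frac{\rho_\theta\, r^{-\delta}}{8\log^7r}
  \ge8h\rho_\theta\theta,
  \qquad
  \nu_\theta\beta_\theta\le\frac{2m}{\log^3r}.
\end{equation}

For each $I$, $\theta$ and $W\subset T$, apply Lemma \ref{dominate}
with $\beta=\beta_\theta$ to the set
$D_s(z_I,W)\cap\{\w_1,\ldots,\w_m\}$, and fix the resulting subset
$D^*(I,\theta,W)$. Given $I$ and $\theta$, say that $W$ {\em votes for}
$l$ if $\Psi_{a_l}(W)\le2^{s+1}\theta$, and $\w_l$ either belongs to
$D^*(I,\theta,W)$ or is beaten by at least $\beta_\theta$ of its
vertices.

If $l\in I$, then every $W\in\EE_{s,\theta}(a_l,z_I)$ votes for $l$.
Therefore
\begin{equation}                                    \label{in}
  \P\{W_\theta\text{ votes for }l\}\ge\rho_\theta
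  \qquad\text{for all }\theta\in\Theta_{s+1}.
\end{equation}
If $l\notin I$, there is $\theta\in\Theta_{s+1}$ for which
$\P\{W_\theta\in\EE_{s+1,\theta}(a_l,z_I)\}<\theta^{b_{s+1}}$, and
$\theta^{b_{s+1}}\le\rho_\theta^2\theta^2$ because
$b_{s+1}\ge2b_s+2$. Every $W$ that votes for $l$ belongs to the family
$\AA$ of Lemma \ref{influence}. Hence by \eqref{beta}, for this
$\theta$,
\begin{equation}                                    \label{out}
  \P\{W_\theta\text{ votes for }l\}
  \le\frac{2h\rho_\theta^2\theta^2}{\theta\eta\beta_\theta}
  \le\frac{\rho_\theta}4 .
\end{equation}

For every $\theta\in\Theta_{s+1}$, draw $\nu_\theta$ independent copies
of $W_\theta$. The same sample is used for all $I$. Let $\widehat I$ be
the set of those $l$ that receive more than $\rho_\theta\nu_\theta/2$
votes for every $\theta$. By \eqref{in}, \eqref{out} and Chernoff's
inequality, each $I$ satisfies
$$
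  \P\{\widehat I\ne I\}\le3^km\exp\big(-\tfrac1{12}\log^2r\big)
  \le\tfrac12 .
$$
So we can fix a sample such that $\widehat I=I$ for at least $2^{m-1}$
sets $I$.

Once the sample is fixed, the values $\Psi_{a_l}(W)$ do not depend on
$I$. Thus $\widehat I$ is determined by the list of the sets
$D^*(I,\theta,W)$, with $(\theta,W)$ running through the sample. Each
of these is a subset of $\{\w_1,\ldots,\w_m\}$ with at most
$\beta_\theta(\log_2m+1)$ elements. By \eqref{beta}, the number of
possible lists is at most
$$
  \exp\Big(C\log^2r\sum_{\theta\in\Theta_{s+1}}\nu_\theta\beta_\theta\Big)
  \le\exp\Big(\frac{C3^km}{\log r}\Big)<2^{m-1},
$$
which is a contradiction.
\endproof

\noindent{\bf Proof of Theorem \ref{discrete}.}
The coordinates are the pairs $(a,y)$, where $a=(\w,\MM)$ is a test and
$y$ runs through a fixed set of representatives of $X/X_{\{\w\}}$.
Their number is $n\le q\cdot q^{d_{h-1}}\le q^{2d_{h-1}}$. To each
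$x\in X$ associate the vector
$$
  f_x(a,y)=\min\{0\le s\le k:\ x-y\in U_s(a)\},
$$
where the minimum of the empty set is taken to be $k+1$. Let
$A=\{f_x:x\in X\}$.

Given $x\ne x'$, use Lemma \ref{balls}(iii) to find a test $a$ with
$x'-x\notin U_k(a)$, and let $y$ represent the coset of $x$. By parts
(i) and (ii) of that lemma, $f_x(a,y)=0$ and $f_{x'}(a,y)=k+1$. This
proves the separation property and shows that $|A|=q^{d_h}$.

Let $m=\lceil r^{1-\delta}\rceil$, and suppose that $km$ coordinates
are $4$-shattered by $A$. The integer parts of their levels belong to
$\{0,\ldots,k-3\}$. Hence $m$ of these coordinates, say
$(a_1,y_1),\ldots,(a_m,y_m)$, have levels with the same integer part
$s$. For every $I\subset[m]$ there is then $x_I\in X$ with
$$
  x_I-y_l\in U_s(a_l)\ \text{ for }l\in I,\qquad
  x_I-y_l\notin U_{s+3}(a_l)\ \text{ for }l\notin I .
$$
Put $z_I=x_I-x_{[m]}$. By Lemma \ref{balls}, $z_I\in U_{s+1}(a_l)$ for
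$l\in I$. For $l\notin I$ we have $z_I\notin U_{s+2}(a_l)$, since
otherwise
$$
  x_I-y_l=z_I+(x_{[m]}-y_l)\in U_{s+2}(a_l)+U_s(a_l)\subset U_{s+3}(a_l).
$$
This contradicts Proposition \ref{noshatter}, applied with $s+1$ in
place of $s$. Hence $\fat(A,4)<km\le2kr^{1-\delta}$.
\endproof

\noindent{\bf Remark.}
Theorem \ref{discrete} also rules out sample compression of linear size
for real-valued classes, when the error is measured in the uniform
norm. Suppose that every $x\in A$ can be reconstructed, with error less
than $(k+1)/2$, from at most $j$ of its labelled coordinates and $j$
further bits. Then $|A|\le(4(k+2)n)^{j+1}$, so $j\ge r/4h$ for large
$r$. This is superlinear in $\fat(A,4)$, however large the ratio
between the permitted error and the scale $4$.

\section{Applications to convex bodies}             \label{s:convex}

At a fixed scale, taking the convex hull changes the dimension only by
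a constant factor. This is a standard consequence of the following
theorem of Mendelson and Vershynin \cite[Theorem 1]{MV2}. If
$A\subset B_\infty^m$ and $0<t<1$, then $A$ contains a $t\sqrt m$-net
in the Euclidean norm of cardinality at most $(2/t)^{C\fat(A,ct)}$.

\begin{lemma}                                       \label{hull}
  There is an absolute constant $0<c_1<1$ such that, for every finite
  nonempty $A\subset B_\infty^n$ and $0<\e<1$, the symmetric convex
  body $K=\conv\big(A\cup(-A)\cup\frac\e4B_\infty^n\big)$ satisfies
  $$
    \VC(K,\e)\le C\e^{-2}\log(2/\e)\,\big(1+\fat(A,c_1\e)\big).
  $$
\end{lemma}

\proof Suppose that $P_\s K$ contains a translate of $[0,\e]^\s$, and
let $m=|\s|\ge1$. By symmetry and convexity, $P_\s K$ contains
$\frac\e2B_\infty^\s$. Every sign vector $\zeta\in\{-1,1\}^\s$
therefore satisfies
$\max_{x\in P_\s A}|\langle\zeta,x\rangle|\ge\e m/2$. Let
$A'\subset P_\s A$ be an $\frac\e4\sqrt m$-net given by the theorem
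just quoted. Then $\max_{x\in A'}|\langle\zeta,x\rangle|\ge\e m/4$ for
every $\zeta$. For a uniformly random $\zeta$, the expectation of this
maximum is at most $\sqrt{2m\log(2|A'|)}$. Thus
$m\le32\e^{-2}\log(2|A'|)$, and the bound on $|A'|$ completes the
proof.
\endproof

\noindent{\bf Proof of Theorem \ref{main}.}
Let $k$ be the least integer with $8/(k+1)\le c_1\e$, so that
$3\le k\le C/\e$. Let $h$ and $\delta$ be as in Theorem
\ref{discrete}. Write
$$
  H=\log(n/v),\qquad M=\min\{v,H\},\qquad r=\lfloor M^{1/5h}\rfloor .
$$
By choosing $L$ large we may take $M$ and $r$ as large as we wish in
terms of $\e$. Let $q$ be the largest power of $2$ with
$q^{2d_{h-1}}\le n/v$. Since $H\ge r^{5h}$ and $d_{h-1}\le r^{h-1}$,
$$
  \log q\ge\frac{H}{4d_{h-1}}\ge r^{3h}.
$$
Apply Theorem \ref{discrete} and map $[0,k+1]$ affinely onto $[-1,1]$.
This gives a set $A_0\subset B_\infty^{n_0}$, with $n_0\le n/v$, whose
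distinct points are at distance $2$ in $\ell_\infty$, and
$$
  \fat(A_0,c_1\e)\le2kr^{1-\delta},\qquad
  \log|A_0|=d_h\log q\ge\frac{rH}{4h}.
$$

For an integer $1\le J\le v$, let $A\subset B_\infty^n$ be the
Cartesian product of $J$ copies of $A_0$, completed by zero
coordinates. A set shattered by $A$ splits into sets shattered by the
factors, so $\fat(A,c_1\e)\le2kJr^{1-\delta}$. The body $K$ of Lemma
\ref{hull} then satisfies $\VC(K,\e)\le C_\e Jr^{1-\delta}$, where
$C_\e\ge1$ depends only on $\e$. Choose
$J=\lfloor v/(C_\e r^{1-\delta})\rfloor$. Then $\VC(K,\e)\le v$, and
$J\ge v/(2C_\e r^{1-\delta})$ because $r\le v^{1/5h}$ and $v$ is large.

For $t<1$, a translate of $tB_\infty^n$ contains at most one point of
$A$. Therefore
$$
  \log N(K,B_\infty^n,t)\ge J\log|A_0|
  \ge\frac{r^\delta}{8hC_\e}\,vH\ge M^{\delta/6h}\,vH .
$$
This is \eqref{lower} with $\gamma=\delta/6h$, and
$\gamma\ge\exp(-\exp(C/\e))$ since $k\le C/\e$.
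\endproof

To use the cell content we record a simple count. Let
$K\subset B_\infty^n$ be convex, $\lambda\ge1$, and
$\VC(K,1/\lambda)\le v$ with $v\ge1$. Only projections of rank $i\le v$
contribute to $\Sigma(\lambda K)$, and each contributes at most
$(2\lambda)^i$. Hence
\begin{equation}                                    \label{cells}
  \Sigma(\lambda K)\le\sum_{i\le v}\binom ni(2\lambda)^i
  \le\Big(2e\lambda\Big(1+\frac nv\Big)\Big)^v .
\end{equation}

\noindent{\bf Proof of Corollary \ref{both}.}
Choose $0<\e<\min\{c/2,1/C\}$, where we may assume that $C\ge1$. For
large $n$, apply Theorem \ref{main} with $v=\lceil\log n\rceil$. The
resulting body satisfies
$$
  \log N(K,[0,1]^n,1)=\log N(K,B_\infty^n,1/2)
  \ge v\log^{1+\gamma}(n/v).
$$
Since $w\log(4n/w)$ increases for $0<w\le n$, the right side of
\eqref{conj} with $t=1/2$ is at most $Cv\log(4n/v)$. By \eqref{cells},
the logarithm of the right side of \eqref{covering} is at most
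$Cv\log(4eCn/v)$. Both are smaller than $v\log^{1+\gamma}(n/v)$ when
$n$ is large.
\endproof

\section{$B_p^n$-entropy}                           \label{s:bp}

We use the main covering theorem of \cite[Section 3]{RV}. Let $\mu$ be
the uniform probability measure on $[m]$. For $\alpha\ge2$, let
${\rm Tower}^\alpha$ be the set of all $x\in\R^m$ such that
$\mu\{|x|>s\}\le\exp(\alpha-\alpha^s)$ for every $s\ge1$. The theorem
gives an absolute constant $C_0\ge1$ such that every compact convex set
$F\subset\R^m$ satisfies
\begin{equation}                                    \label{tower}
  N(F,{\rm Tower}^\alpha,1)\le\Sigma(C_0F)^\alpha .
\end{equation}
We combine it with a random choice of coordinates, as in
\cite{MV1,MV2,RV}.

\medskip
\noindent{\bf Proof of Theorem \ref{bp}.}
(i) We prove the estimate for $0<\e\le1$. We may assume that
$\e\ge1/\log(ep)$, since the estimate for this value of $\e$ implies
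the estimate for all smaller ones. Put $\alpha=2p^\e$. If
$x\in{\rm Tower}^\alpha$ and $s\ge2/\e$, then
$$
  \mu\{|x|>s\}\le\exp(-\alpha^s/2)\le\exp(-p2^{s-1})\le e^{-ps}.
$$
Integrating this tail gives $\|x\|_{L_p(\mu)}^p\le(2/\e)^p+1$, so
$\|x\|_{L_p(\mu)}\le3/\e$.

Let $A$ be a maximal subset of $K$ whose points are at distance at
least $t$ in the norm $n^{-1/p}\|\cdot\|_p$. It suffices to bound
$H=\log|A|$, and we may assume that $|A|\ge2$. Select
$m=\lceil17(2/t)^pH\rceil$ coordinates independently and uniformly, and
let $K'\subset B_\infty^m$ be the image of $K$ under this selection.
For distinct $x,y\in A$, the numbers $|x(i)-y(i)|^p/2^p$ lie in $[0,1]$
and have mean at least $(t/2)^p$. By Chernoff's inequality, their
sample mean is below half of this value with probability at most
$e^{-17H/8}$. So for some selection, the images of the points of $A$
are at distance at least $t/2$ in $L_p(\mu)$.

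Put $\lambda=15/(\e t)$ and $v=\VC(K,1/(C_0\lambda))$. Repeated
coordinates cannot both occur in a projection containing a cube, so
$\VC(K',1/(C_0\lambda))\le v$. By \eqref{tower}, $K'$ is covered by
$\Sigma(C_0\lambda K')^\alpha$ balls of radius $t/5$ in $L_p(\mu)$, and
each of them contains the image of at most one point of $A$. In
particular $v\ge1$. Now \eqref{cells} gives
$$
  \frac Hv\le\alpha\log\Big(2eC_0\lambda\Big(1+\frac mv\Big)\Big)
  \le\alpha\log\Big(1+\frac Hv\Big)+C\alpha p\log(2/t).
$$
Finally, $\alpha\log(1+y)\le\frac12(1+y)+\alpha\log(2\alpha)$ for
$y\ge0$, and $\alpha\le2p$. Therefore $H\le C\alpha p\log(2/t)\,v$, as
required.

(ii) Apply Theorem \ref{main} with $v=\lceil p\rceil$ and
$n=\lfloor e^p\rfloor$. For large $p$ we have
$p/2\le\log(n/v)\le v$, and
$\frac13n^{1/p}B_p^n\subset\frac e3B_\infty^n$. Since $e/3<1$,
$$
  \log N(K,n^{1/p}B_p^n,1/3)\ge v\,(p/2)^{1+\gamma}
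  \ge p^{1+\gamma/2}\,\VC(K,\e).
$$
Moreover $\VC(K,\e)\ge1$, because $K$ is convex and is not contained in
a translate of $\frac12B_\infty^n$.
\endproof

\end{document}
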